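\documentclass{amsart}

\usepackage[T1]{fontenc}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\BMO}{BMO}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dive}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}

\title[Atomic decompositions of finite length and the Jacobian problem]{Atomic decompositions of finite length and the Jacobian problem of Coifman, Lions, Meyer, and Semmes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Given $d\ge 2$ and $d/(d+1)<p<\infty$, we prove that every element of the Hardy space $\HH^p(\R^d)$ is the sum of two Jacobians of maps with gradient in $L^{dp}$, and that a generic element is not a single Jacobian. There is even a continuous function with compact support and mean zero which is not the Jacobian of any map in $W^{1,d}_\loc$. This answers a question of Coifman, Lions, Meyer, and Semmes in the negative, disproves a conjecture of Iwaniec, and shows that the atomic decomposition of the predual of $\BMO$ by Jacobians has length exactly two.
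\end{abstract}

\maketitle

\section{Introduction}
Let $E$ be a Banach space whose norm is a supremum over a family of operators. D'Onofrio, Greco, Perfekt, Sbordone, and Schiattarella \cite{DGPSS20} showed, under mild hypotheses, that $E$ has a predual whose elements are absolutely convergent series of atoms, and they applied this to the space $\mathcal B$ of Bourgain, Brezis, and Mironescu \cite{BBM15}. Such decompositions come from duality, which says nothing about the number of atoms that are really needed.

A well-known instance of this question concerns $E=\BMO(\R^d)$, $d\ge2$, with Jacobians as atoms. Coifman, Lions, Meyer, and Semmes \cite{CLMS93} proved that the Jacobian $Ju$ of a map $u\colon\R^d\to\R^d$ satisfies
\begin{equation}\label{eq:clms}
\|Ju\|_{\HH^p}\le C\|Du\|_{L^{dp}}^d,\qquad \frac d{d+1}<p<\infty,
\end{equation}
where $\HH^p$ is the real Hardy space, equal to $L^p$ for $p>1$. They also used duality with $\BMO$ to expand the elements of $\HH^1$ in series of such quantities, and asked whether one term is enough. That is, is $J\colon\dot W^{1,d}(\R^d;\R^d)\to\HH^1$ surjective? Iwaniec \cite{Iwa97} conjectured that $J\colon \dot W^{1,dp}\to\HH^p$ is surjective for every $1\le p<\infty$, and even has a continuous right inverse.

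Hyt\"onen \cite{Hyt21} obtained the infinite series for all $1\le p<\infty$. Lindberg \cite{Lin17} showed that surjectivity fails if $\dot W^{1,dp}$ is replaced by the inhomogeneous space $W^{1,dp}$. Guerra, Koch, and Lindberg proved that the conjectured surjectivity is equivalent to an a priori estimate \cite{GKL23}, and obtained non-existence results for the Dirichlet problem \cite{GKL21}. Positive H\"older continuous data admit classical solutions \cite{DM90}, and positive continuous data admit H\"older continuous weak solutions \cite{RY96}, but not always bi-Lipschitz ones \cite{BK98, McM98}. See \cite{Tak25} for Lipschitz maps and bounded data. To our knowledge, the question of \cite{CLMS93} has remained open, and no finite number of Jacobians was known to suffice for any $p$. The purpose of this paper is to determine this number in the whole range of \eqref{eq:clms}.

Let $s_d=d^2/(d+1)$. For $u\in W^{1,s}_\loc$ with $s>s_d$, we understand $Ju$ as the distribution
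$$Ju=\dive(u_1\cof_1Du),$$
where $\cof_aDu$ is the $a$th row of the cofactor matrix. It equals $\det Du$ when $s\ge d$. Cubes are open and parallel to the axes, $Q_0=(0,1)^d$, and all functions are real. Our first result is that one Jacobian is not enough, even locally and even for continuous data.

\begin{theorem}\label{thm:one}
Let $d\ge2$.
\begin{itemize}
\item There is a continuous function $f$ on $\R^d$, supported in $\overline{Q_0}$ and with $\int f=0$, such that $Ju=f$ has no solution $u\in W^{1,s}(Q_0;\R^d)$ for any $s>s_d$.
\item Let $d/(d+1)<p<\infty$. The set of those $f\in\HH^p(\R^d)$ for which $Ju=f$ has a solution $u\in W^{1,s}(Q;\R^d)$, for some cube $Q$ and some $s>s_d$, is meagre in $\HH^p(\R^d)$.
\end{itemize}
In particular, $J\colon\dot W^{1,dp}(\R^d;\R^d)\to\HH^p(\R^d)$ is never surjective.
\end{theorem}
\begin{remark}
The function $f$ of the first statement is a multiple of a single atom, both for $\HH^p$ and for the predual of $\mathcal B$. No boundary condition is imposed on $u$. For $s<d$ it is essential to use the distributional Jacobian, since the pointwise determinant can then be prescribed \cite{KRW15}.
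\end{remark}

Our second result is that two Jacobians are always enough.

\begin{theorem}\label{thm:two}
Let $d\ge2$ and $d/(d+1)<p<\infty$. For every $f\in\HH^p(\R^d)$ there are $u,v\in\dot W^{1,dp}(\R^d;\R^d)$ such that
$$f=Ju+Jv,\qquad \|Du\|_{L^{dp}}^d+\|Dv\|_{L^{dp}}^d\le C\|f\|_{\HH^p},$$
where $C$ depends only on $d$ and $p$.
\end{theorem}
\begin{remark}
Both theorems rest on the linearization of $J$ at a matrix $A$, which has a bounded right inverse only if $\det A\ne0$. Where $f$ vanishes, a single map must have a singular gradient. We show that this forces it to pay separately for each new scale of oscillation in $f$. A difference of two Jacobians can instead vanish while both gradients are invertible.

The scheme of forcing a gain at each of many scales goes back to \cite{BK98, McM98}, where the quantity that grows is a Lipschitz constant. Here it is a convex energy, and the gain comes from the logarithm in M\"uller's $L\log L$ estimate \cite{Mul90b}. Baire's theorem is used as in \cite{Lin17, GKL23}. The proof of Theorem~\ref{thm:two} combines linearization, as in \cite{DM90}, with Lipschitz truncation, as in \cite{AF84}.
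\end{remark}

We will use two classical facts about maps in $W^{1,s}_\loc$, $s>s_d$.
\begin{itemize}
\item[(J1)] If $u_n\rightharpoonup u$ in $W^{1,s}_\loc$, then $Ju_n\to Ju$ in the sense of distributions, and likewise for all minors of lower order \cite{Bal77}.
\item[(J2)] If $Ju$ is a locally integrable function, then $Ju=\det Du$ a.e.\ \cite{Mul90a}.
\end{itemize}

\section{Lower bounds for the energy}\label{sec:lower}
In this section we fix $s$ with $s_d<s\le d$. For $d\times d$ matrices, with the Euclidean norm, let
$$\Phi(A)=(1+|A|^2)^{s/2},\qquad V(B)=\begin{cases}|B|^2,&|B|\le1,\\ |B|^s,&|B|>1.\end{cases}$$
The function $\Phi$ has a positive definite Hessian and grows like $|A|^s$, where $s>1$. Hence for every $M$ there is a constant $c_M>0$ such that
\begin{equation}\label{eq:convex}
\Phi(A+B)\ge\Phi(A)+\Phi'(A):B+c_MV(B),\qquad |A|\le M.
\end{equation}
Without the last term, \eqref{eq:convex} holds for every $A$. Let
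$$\mathcal A=\Bigl\{f\in C_c^\infty(Q_0)\,:\,|f|\le1,\ \int f=0\Bigr\}.$$
We first find a datum that is expensive to produce near any singular matrix of bounded size, in comparison with the measure of its support.

\begin{lemma}\label{lem:cell}
For all $M,K\ge1$ there is a non-zero $g\in\mathcal A$ such that
$$\int_{Q_0}V(Du-A)\,dx\ge K|\supp g|$$
whenever $u\in W^{1,s}(Q_0;\R^d)$, $Ju=g$, $\det A=0$, and $|A|\le M$.
\end{lemma}
\begin{proof}
The statement is invariant under the rescaling $u\mapsto r^{-1}u(x_0+r\,\cdot\,)$, so we may replace $Q_0$ by $Q=(-3L,3L)^d$. Fix a non-zero function $\beta\in C_c^\infty(B(0,1))$ with $0\le\beta\le1/2$. For an integer $N\ge 2$, $R=2^N$, and $L\ge10R$, let
$$g(x)=2\beta(x)-\beta(x-8Re_1)-\beta(x-8Re_2).$$
Suppose that the conclusion fails for some $u$ and $A$. Then $w=u-Ax$ satisfies
\begin{equation}\label{eq:small}
\int_QV(Dw)\,dx\le C.
\end{equation}
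In this proof $C$ depends only on $d,s,M,K$, while $C_N$ may also depend on $N$. We will reach a contradiction by choosing first $N$ and then $L$ large.

Since $\det A=0$, the rows of $\cof A$ lie in $\ker A$, and they vanish if $\dim\ker A\ge2$. Thus $\cof A=a\otimes e$, where $|e|=1$ and $|a|\le C$. Expanding the determinant gives
\begin{equation}\label{eq:expand}
g=a\cdot\partial_ew+\sum_\mu c_\mu\,\mu(Dw),\qquad |c_\mu|\le C,
\end{equation}
where $\mu$ runs over the minors of orders $2,\dots,d$, and the minor of order $d$ is understood as $Jw$. This is clear for smooth maps, and follows in general by approximation.

Write $x=x'+te$ with $x'\perp e$. Choose an even function $\psi\in C_c^\infty((-2,2))$ with $0\le\psi\le1$ and $\psi=1$ on $[-1,1]$. Let
$$\varphi(x')=\sum_{j=0}^{N-1}\psi(2^{-j}|x'|)-\kappa\,\psi(2^{-N}|x'|),\qquad \kappa=\sum_{j=0}^{N-1}2^{(j-N)(d-1)}<1.$$
Then $\int_{e^\perp}\varphi=0$ and $\varphi\le N$. Moreover, $\varphi\ge N-1$ for $|x'|\le1$, and $\varphi=0$ for $|x'|\ge2R$. We test \eqref{eq:expand} against
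$$\phi(x)=\varphi(x')\psi(t/L).$$
At least one of $e_1,e_2$ satisfies $|e_i'|\ge1/\sqrt2$, and $\phi$ vanishes on the support of the corresponding negative term of $g$. Therefore
\begin{equation}\label{eq:gain}
\int g\phi\,dx\ge(N-2)\int\beta\,dx.
\end{equation}

Consider the linear term. Let $Z=\{|x'|<2R,\ |t|<2L\}$. We integrate by parts in $t$, and then apply the Poincar\'e inequality on each cross-section of $Z$, using that $\varphi$ has mean zero. By \eqref{eq:small},
\begin{equation}\label{eq:linear}
\Bigl|\int\phi\,a\cdot\partial_ew\,dx\Bigr|\le\frac{C_N}L\int_Z|Dw|\,dx\le\frac{C_N}L\bigl(1+|Z|^{1/2}\bigr)\le C_NL^{-1/2}.
\end{equation}

Next let $\mu$ be a minor of order $k\ge 2$, and put $\tau=kd/(d+1)$, so that $1<\tau<\min(k,s)$. For $G\ge0$ and a ball $B$, write $G_B=(|B|^{-1}\int_BG^\tau)^{1/\tau}$. If $B\subset Q$ has radius $\rho$, and $\zeta\in C_c^\infty(B)$ satisfies $|\nabla\zeta|\le C/\rho$, then
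\begin{equation}\label{eq:minor}
|\langle\mu(Dw),\zeta\rangle|\le C|B|\,\bigl(|Dw|_B\bigr)^k.
\end{equation}
Indeed, $\mu(Dw)$ is the divergence of the product of a component of $w$, minus its mean on $B$, with a vector of minors of order $k-1$. So \eqref{eq:minor} follows from the H\"older and Sobolev--Poincar\'e inequalities, since $(1/\tau-1/d)+(k-1)/\tau=1$.

Using a partition of unity in $t$ at scale $2^j$, we write $\psi(2^{-j}|x'|)\psi(t/L)$, $0\le j\le N$, as a finite sum of functions $\zeta_{j,i}$. They are supported in the balls $B_{j,i}=B(2^jie,2^{j+2})\subset Q$ and satisfy $|\nabla\zeta_{j,i}|\le C2^{-j}$. These balls have measure at least $1/C$, and they contain the pairwise disjoint sets
$$\{2^{j-1}\le|x'|<2^j,\ 2^ji\le t<2^j(i+1)\},$$
of comparable measure. For $\tau<r\le k$, the maximal theorem therefore gives
\begin{equation}\label{eq:sparse}
\sum_{j,i}|B_{j,i}|\,(G_{B_{j,i}})^k\le C\|G\|_{L^r}^{k-r}\int\bigl(\mathcal M(G^\tau)\bigr)^{r/\tau}\,dx\le C\|G\|_{L^r}^k,
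\end{equation}
where $\mathcal M$ is the Hardy--Littlewood maximal operator. We apply \eqref{eq:sparse} to $G=|Dw|\chi_{\{|Dw|\le1\}}$ with $r=k$, and to $G=|Dw|\chi_{\{|Dw|>1\}}$ with $r=\min(k,s)$, extending both by zero outside $Q$. In both cases $\|G\|_{L^r}\le C$ by \eqref{eq:small}. With \eqref{eq:minor} this yields $|\langle\mu(Dw),\phi\rangle|\le C$.

Combining this with \eqref{eq:expand}, \eqref{eq:gain}, and \eqref{eq:linear}, we find that
$$(N-2)\int\beta\,dx\le C+C_NL^{-1/2}.$$
This is false for suitable $N$ and $L$, which can be chosen independently of $u$ and $A$.
\end{proof}

For a distribution $f$ on $Q_0$, define
$$\EE(f)=\inf\Bigl\{\int_{Q_0}\Phi(Du)\,dx\,:\,u\in W^{1,s}(Q_0;\R^d),\ Ju=f\Bigr\},$$
with $\inf\emptyset=\infty$. We now show that the costs of Lemma~\ref{lem:cell} add up over widely separated scales.

\begin{lemma}\label{lem:unbounded}
We have that $\sup_{f\in\mathcal A}\EE(f)=\infty$.
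\end{lemma}
\begin{proof}
Suppose that $\EE\le m$ on $\mathcal A$, and choose $M\ge1$ with $mM^{-s}\le1/4$. Given $K\ge1$, let $g$ be as in Lemma~\ref{lem:cell}, and let $\vartheta=|\supp g|>0$. We claim that for every $f\in\mathcal A$ with $|\supp f|\le1/2$ there is an $\tilde f\in\mathcal A$ such that
\begin{equation}\label{eq:step}
|\supp\tilde f|\le|\supp f|+\vartheta,\qquad \EE(\tilde f)\ge\EE(f)+c_MK\vartheta/8.
\end{equation}
Starting from $f=0$, the claim can be applied at least $1/(2\vartheta)$ times. This gives $m\ge c_MK/16$, which is absurd, since $M$ does not depend on $K$.

To prove the claim, divide $Q_0$ into cubes of side $1/n$, and let $\mathcal F_n$ consist of those that do not meet $\supp f$. Let $g_Q$ be the copy of $g$ in $Q$, obtained by translation and dilation of the variable, and put
$$f_n=f+\sum_{Q\in\mathcal F_n}g_Q.$$
Then $f_n\in\mathcal A$, $|\supp f_n|\le|\supp f|+\vartheta$, and $f_n\to f$ in the sense of distributions. Choose maps $u_n$ of mean zero with $Ju_n=f_n$ and $\int\Phi(Du_n)\le\EE(f_n)+1/n$. Passing to a subsequence, we have that $u_n\rightharpoonup u$ in $W^{1,s}(Q_0)$. By (J1), $Ju=f$, and so
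$$\EE(f)\le\int_{Q_0}\Phi(Du)\,dx\le m.$$
By (J2), $\det Du=0$ almost everywhere outside $\supp f$.

For $y\in Q_0$, let $A_n^y$ be the step function that equals $Du(x_Q+y/n)$ on the cube $Q=x_Q+n^{-1}Q_0$ of the subdivision. Then
$$\int_{Q_0}\|A_n^y-Du\|_{L^s}^s\,dy=\sum_Q\frac1{|Q|}\int_Q\int_Q|Du(x)-Du(\tilde x)|^s\,dx\,d\tilde x\to0.$$
We can thus choose $A_n=A_n^{y_n}$ so that $A_n\to Du$ in $L^s$ and $\det A_n=0$ on every $Q\in\mathcal F_n$.

Let $\mathcal G_n$ consist of the cubes of $\mathcal F_n$ on which $|A_n|\le M$. The total measure of $\mathcal F_n$ tends to $1-|\supp f|\ge1/2$, while $|\{|A_n|>M\}|\le1/4+o(1)$ by Chebyshev's inequality. Hence $\mathcal G_n$ has total measure at least $1/4-o(1)$. On each $Q\in\mathcal G_n$ we have that $Ju_n=g_Q$, and Lemma~\ref{lem:cell} gives, after rescaling,
$$\int_QV(Du_n-A_n)\,dx\ge K\vartheta|Q|.$$
It now follows from \eqref{eq:convex} that
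$$\int_{Q_0}\Phi(Du_n)\ge\int_{Q_0}\Phi(A_n)+\int_{Q_0}\Phi'(A_n):(Du_n-A_n)+c_MK\vartheta\,\bigl(\tfrac14-o(1)\bigr).$$
The first integral on the right tends to $\int\Phi(Du)\ge\EE(f)$. The second tends to zero, since $\Phi'(A_n)$ converges strongly in $L^{s/(s-1)}$ and $Du_n-A_n\rightharpoonup0$ in $L^s$. Therefore $\tilde f=f_n$ satisfies \eqref{eq:step} for large $n$ in the subsequence.
\end{proof}

\section{Approximate solutions}\label{sec:approx}
In this section we fix $q>d$, and constants depend only on $d$ and $q$. Let $\Omega\subset\R^d$ be an open set of finite measure, and let $\varrho(x)=\dist(x,\R^d\setminus\Omega)$. Note that $\varrho\le C|\Omega|^{1/d}$ and that $\varrho(x)\to0$ as $x\to\infty$.

Let $X_\Omega$ be the Banach space of continuous maps $w\colon\R^d\to\R^d$ that vanish outside $\Omega$ and satisfy $Dw\in L^q$, normed by $\|Dw\|_{L^q}$. For $w\in X_\Omega$, put
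$$w^\sharp(x)=\sup_{y\ne x}\frac{|w(x)-w(y)|}{|x-y|}.$$
Morrey's inequality gives $w^\sharp\le C(\mathcal M|Dw|^r)^{1/r}$ for a fixed $r\in(d,q)$. Hence
\begin{equation}\label{eq:sharp}
\|w^\sharp\|_{L^q}\le C\|Dw\|_{L^q},\qquad |Dw|+|w|/\varrho\le Cw^\sharp\quad\text{a.e.\ in }\Omega.
\end{equation}
Let $Y_\Omega$ be the space of vector fields $G$ on $\R^d$ such that the distribution $\dive G$ is a function, both $G$ and $\dive G$ vanish almost everywhere outside $\Omega$, and
$$\|G\|_\Omega=\|\dive G\|_{L^q}+\|G/\varrho\|_{L^q(\Omega)}<\infty.$$
This norm does not increase when $\Omega$ is enlarged. By H\"older's inequality,
\begin{equation}\label{eq:L1}
\|G\|_{L^1}\le C|\Omega|^{1+1/d-1/q}\|G\|_\Omega.
\end{equation}

We begin by constructing a map which vanishes outside $\Omega$ and whose gradient is uniformly invertible in $\Omega$. Let $\mathcal K_n$, $n\in\Z$, be the triangulation of $\R^d$ cut out by the hyperplanes $x_a\in2^{-n}\Z$ and $x_a-x_b\in2^{-n}\Z$. Its vertex set is $2^{-n}\Z^d$, its simplices have diameter $2^{-n}\sqrt d$, and it is refined by $\mathcal K_{n+1}$.

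\begin{lemma}\label{lem:background}
There is a $C$-Lipschitz map $\theta\colon\R^d\to\R^d$ with $|\theta|\le C\varrho$ such that, almost everywhere in $\Omega$, $D\theta$ is an invertible matrix with integer entries. Moreover, $\theta$ is affine on each simplex of $\mathcal K_n$ on which $2^n\varrho\ge8\sqrt d$.
\end{lemma}
\begin{proof}
For $\xi\in2^{-n}\Z^d$, let $\eta_{n,\xi}$ be the continuous function, affine on the simplices of $\mathcal K_n$, which equals $2^{-n}$ at $\xi$ and vanishes at all other vertices. The entries of its gradient lie in $\{0,\pm1\}$. We look for $\theta$ in the form
$$\theta=\sum c_{n,\xi}\,\eta_{n,\xi},\qquad c_{n,\xi}\in\Z^d,$$
the sum running over the pairs with $2\sqrt d\le2^n\varrho(\xi)\le7\sqrt d$. On the support of such an $\eta_{n,\xi}$ we have that $\sqrt d\le2^n\varrho\le8\sqrt d$. Thus each support meets a bounded number of the others. If the coefficients are bounded by a dimensional constant, then all assertions follow, except for invertibility.

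Let $x\in\Omega$ lie on none of the hyperplanes, and choose $n$ with $3\sqrt d\le2^n\varrho(x)\le6\sqrt d$. All vertices of the simplex of $\mathcal K_n$ containing $x$ occur in the sum. Hence $\det D\theta(x)$ is a non-zero polynomial in finitely many of the entries of the vectors $c_{n,\xi}$. It has degree at most one in each of these variables. As $x$ varies, each variable occurs in at most $N_0=N_0(d)$ distinct polynomials.

We assign values to the variables one at a time, keeping every polynomial non-zero as a polynomial in the remaining variables. Each polynomial excludes at most one value, so a value in $\{0,\dots,N_0\}$ is always available.
\end{proof}

The linearization of $J$ at $\theta$ is
$$\LL w=\cof D\theta:Dw=\dive\bigl((\cof D\theta)^Tw\bigr).$$

\begin{lemma}\label{lem:inverse}
There is a linear operator $S\colon Y_\Omega\to X_\Omega$ such that $\|S\|\le C$ and $\LL SG=\dive G$. If $(G_n)$ is bounded in $Y_\Omega$ and converges to $G\in Y_\Omega$ in the sense of distributions, then $SG_n\to SG$ pointwise.
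\end{lemma}
\begin{proof}
Take a Whitney decomposition of $\Omega$ into dyadic cubes $Q_i$ of side $\ell_i$, with $\diam Q_i\le\dist(Q_i,\R^d\setminus\Omega)\le4\diam Q_i$. The concentric cubes $Q_i^*=\frac98Q_i$ are locally finite in $\Omega$ and have bounded overlap. There is a partition of unity $\varphi_i\in C_c^\infty(Q_i^*)$ with $|\nabla\varphi_i|\le C/\varrho$; see \cite[Chapter~VI]{Ste70}. Let $2^{-n}=\ell_i/16$. Then $Q_i^*$ is made up of a fixed number of simplices of $\mathcal K_n$, and $\theta$ is affine on each of them.

We first solve $\LL w=g$ in $W_0^{1,q}(Q_i^*)$, for $g\in L^q(Q_i^*)$ of mean zero. Suppose that two of the simplices, $\Delta$ and $\Delta'$, share a facet $\Sigma$, with unit normal $\nu$ pointing out of $\Delta$. Let $A=D\theta|_\Delta$, and let $\psi\ge0$ be a smooth function, supported in the interior of $\Delta\cup\Delta'$, which does not vanish identically on $\Sigma$. Then $w=\psi\,(\cof A)\nu$ satisfies
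$$\int_\Delta\LL w=-\int_{\Delta'}\LL w=|(\cof A)\nu|^2\int_\Sigma\psi>0.$$
Any two simplices are joined by a chain of adjacent ones. Subtracting a linear combination of these functions $\LL w$, we can therefore arrange that $g$ has mean zero on every simplex $\Delta$. On $\Delta$, Bogovski\u\i's operator \cite{Bog79} provides a solution $y\in W_0^{1,q}(\Delta)$ of $\dive y=g$, depending linearly and boundedly on $g$, and we take $w=(\cof A)^{-T}y$.

This defines a linear solution operator $S_i$ with $\|DS_ig\|_{L^q}\le C\|g\|_{L^q}$. The constant is uniform because, after rescaling $Q_i^*$ to unit size, there are only finitely many possibilities for $D\theta$ on it.

For $G\in Y_\Omega$, the function $g_i=\dive(\varphi_iG)$ has mean zero, and $|g_i|\le C(|\dive G|+|G|/\varrho)\chi_{Q_i^*}$. We set $SG=\sum_iS_ig_i$. The bound on $S$ follows from bounded overlap, and $\LL SG=\sum_i g_i=\dive G$. For the last assertion, note that for each $i$ the functions $\dive(\varphi_iG_n)$ converge weakly in $L^q$, and that $W_0^{1,q}(Q_i^*)$ embeds compactly in the continuous functions.
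\end{proof}

We can now absorb $\dive G$ into a difference of two Jacobians, up to an error carried by a small set.

\begin{lemma}\label{lem:step}
There is a constant $C_0=C_0(d,q)\ge2$ with the following property. Let $0<\delta\le1$, let $u,v\colon\R^d\to\R^d$ be $\delta$-Lipschitz, and let $G\in Y_\Omega$. Then there are $C_0$-Lipschitz maps $u',v'$, equal to $u,v$ outside $\Omega$, an open set $\Omega'\subset\Omega$, and $G'\in Y_{\Omega'}$ such that
\begin{gather}
Ju'-Jv'+\dive G'=Ju-Jv+\dive G,\label{eq:identity}\\
\|G'\|_{\Omega'}+|\Omega'|^{1/q}\le C_0\bigl(\|G\|_\Omega+\delta|\Omega|^{1/q}\bigr).\label{eq:estimate}
\end{gather}
\end{lemma}
\begin{proof}
Let $0<\varepsilon\le1$, to be chosen. For $w\in X_\Omega$, define $Tw$ by
$$(Tw)_a(x)=\inf_{y\in\R^d}\bigl(\max\{w_a(y),-\varepsilon\varrho(y)\}+\varepsilon|x-y|\bigr),\qquad a=1,\dots,d.$$
Each component is $\varepsilon$-Lipschitz and at least $-\varepsilon\varrho$, and hence vanishes outside $\Omega$. The map $T$ is continuous for the uniform norm. If $w^\sharp(x)\le\varepsilon$, then $|w(x)|\le\varepsilon\varrho(x)$, the infimum is attained at $y=x$, and $Tw(x)=w(x)$. By \eqref{eq:sharp}, it follows that $z=Tw$ satisfies
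\begin{equation}\label{eq:trunc}
|Dz|+|z|/\varrho\le C\min(\varepsilon,w^\sharp)\quad\text{a.e.\ in }\Omega.
\end{equation}

We will take $u'=u+\theta+z$ and $v'=v+\theta$. Expand $Ju'$ and $Jv'$ multilinearly into terms $\det Dy$, where each component $y_a$ is one of $u_a,v_a,\theta_a,z_a$. In the difference $Ju'-Jv'$ the two copies of $J\theta$ cancel. Apart from $Ju-Jv+\LL z$, there remain terms of two kinds.
\begin{itemize}
\item Terms containing a component of $u$ or $v$, and also a component $y_a$ of $\theta$ or $z$. Here $|\cof_aDy|\le C\delta$.
\item Terms containing at least two components of $z$. Letting $y_a$ be one of them, we have that $|\cof_aDy|\le C\varepsilon$.
\end{itemize}
In both cases we write $\det Dy=\dive(y_a\cof_aDy)=\nabla y_a\cdot\cof_aDy$. Adding up, we obtain
\begin{equation}\label{eq:linearized}
J(u+\theta+z)-J(v+\theta)=Ju-Jv+\LL z+\dive H(z),
\end{equation}
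where $H(z)\in Y_\Omega$ is a signed sum of the fields $y_a\cof_aDy$. By Lemma~\ref{lem:background}, \eqref{eq:sharp}, and \eqref{eq:trunc},
$$\|H(Tw)\|_\Omega\le C\bigl(\delta|\Omega|^{1/q}+\varepsilon\|Dw\|_{L^q}\bigr).$$

Consider the map $\Psi(w)=S(G-H(Tw))$. For a constant $C_1\ge1$,
$$\|D\Psi(w)\|_{L^q}\le C_1\bigl(\|G\|_\Omega+\delta|\Omega|^{1/q}+\varepsilon\|Dw\|_{L^q}\bigr).$$
Let $\varepsilon=1/(2C_1)$ and $r_0=2C_1(\|G\|_\Omega+\delta|\Omega|^{1/q})$. Then $\Psi$ maps the ball $\mathcal C=\{w\in X_\Omega:\|Dw\|_{L^q}\le r_0\}$ into itself.

The elements of $\mathcal C$ are uniformly H\"older continuous and satisfy $|w|\le Cr_0\varrho^{1-d/q}$. Thus $\mathcal C$ is convex and compact in the uniform norm. If $w_n\to w$ uniformly in $\mathcal C$, then $Tw_n\to Tw$ uniformly, with bounded Lipschitz constants. By (J1), $H(Tw_n)\to H(Tw)$ in the sense of distributions. By Lemma~\ref{lem:inverse}, $\Psi(w_n)\to\Psi(w)$ pointwise, and hence uniformly, by compactness. Schauder's theorem therefore provides a fixed point $w\in\mathcal C$. With $z=Tw$, it satisfies
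\begin{equation}\label{eq:fixed}
\LL w+\dive H(z)=\dive G.
\end{equation}

Let $\Omega'=\{w\ne z\}$ and $G'=(\cof D\theta)^T(w-z)$. Then $\dive G'=\LL(w-z)$, so \eqref{eq:identity} follows from \eqref{eq:linearized} and \eqref{eq:fixed}. Since $\Omega'\subset\{w^\sharp>\varepsilon\}$, we have that $|\Omega'|^{1/q}\le Cr_0$. Finally, $w-z\in X_{\Omega'}$, and $\|D(w-z)\|_{L^q}\le Cr_0$ by \eqref{eq:trunc}. Applying \eqref{eq:sharp} in $\Omega'$ gives $\|G'\|_{\Omega'}\le Cr_0$, which proves \eqref{eq:estimate}.
\end{proof}

\section{The Hardy space}\label{sec:hardy}
Throughout this section $d/(d+1)<p<\infty$. We recall from \cite[Chapter~III]{Ste93} that the Riesz transforms $R_a$ are bounded on $\HH^p$, and that bounded functions with compact support and mean zero are dense in $\HH^p$. Such a function, supported in a fixed ball, has $\HH^p$-norm at most a constant times its $L^{\max(2,p)}$-norm.

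\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $E$ be either $\HH^p$, or the Banach space of continuous functions with mean zero supported in $\overline{Q_0}$. In the first case let $Q$ be any cube, and in the second let $Q=Q_0$. For $s_d<s\le d$ and $m\in\mathbb N$, let $E(Q,s,m)$ be the set of $f\in E$ such that $f=Ju$ in $Q$ for some $u\in W^{1,s}(Q;\R^d)$ with $\int_Q|Du|^s\le m$. By weak compactness and (J1), this set is closed in $E$. It is enough to show that its interior is empty. Both statements then follow from Baire's theorem, since we may restrict ourselves to rational $s\le d$ and to cubes with rational vertices.

The elements of $E$ that vanish on some cube $Q'\subset Q$ are dense. In the second case this is clear, since functions with compact support in $Q_0$ are dense. In the first case, let $f$ be bounded, with compact support and mean zero. Fix a bounded function $\beta$, compactly supported outside $Q$, with $\int\beta=1$. Then $f-f\chi_{Q'}+\beta\int_{Q'}f$ vanishes on $Q'$, and tends to $f$ in $\HH^p$ as $|Q'|\to0$.

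Suppose that $E(Q,s,m)$ has an interior point $f$. We may assume that $f=0$ on a cube $Q'\subset Q$. The copies $g_{Q'}$ of the functions $g\in\mathcal A$ form a bounded subset of $E$. So there is a $\sigma>0$ such that $f+\sigma g_{Q'}\in E(Q,s,m)$ for every $g\in\mathcal A$. Restricting the corresponding solutions to $Q'$ and rescaling, we find that $\EE$ is bounded on $\mathcal A$. This contradicts Lemma~\ref{lem:unbounded}.
\end{proof}

For Theorem~\ref{thm:two} we need the pointwise description of Hardy--Sobolev functions, due to Haj\l asz \cite{Haj96} for $p>1$ and to Koskela and Saksman \cite[Theorem~1]{KS08} for $d/(d+1)<p\le1$. If the first derivatives of a tempered distribution $F$ lie in $\HH^p$, then $F\in L^1_\loc$, and there is a function $h\colon\R^d\to[0,\infty]$ such that
\begin{equation}\label{eq:hajlasz}
|F(x)-F(y)|\le|x-y|\bigl(h(x)+h(y)\bigr),\qquad \|h\|_{L^p}\le C\|DF\|_{\HH^p}.
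\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
We may assume that $\|f\|_{\HH^p}=1$. Fix $q>\max(d,dp)$, and let $\alpha=dp/q<1$. With $C_0$ as in Lemma~\ref{lem:step}, choose $\delta\in(0,1)$ so that $C_0^{1+\alpha}\delta^{1-\alpha}\le1/2$. Put
$$\gamma=C_0/\delta,\qquad \Lambda_j=\gamma^j,\quad j\in\Z.$$
From now on, constants depend only on $d$ and $p$.

For each $a$, the field $(-R_aR_bf)_{b=1}^d$ is curl-free, and hence a gradient. We thus obtain a vector field $F$ with $\dive F=f$ and $\|DF\|_{\HH^p}\le C$. Let $h$ be as in \eqref{eq:hajlasz}, and let $m_j=|\{h>\Lambda_j^d\}|$. Then
\begin{equation}\label{eq:levels}
\sum_{j\in\Z}\Lambda_j^{dp}m_j\le C.
\end{equation}
By McShane's extension theorem, there is a $C\Lambda_j^d$-Lipschitz map $F_j$ that agrees with $F$ on $\{h\le\Lambda_j^d\}$. The open set $U_j=\{F_{j+1}\ne F_j\}$ has measure at most $m_j$. Therefore $F_{j+1}-F_j\in Y_{U_j}$, with
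$$\|F_{j+1}-F_j\|_{U_j}\le C\Lambda_j^dm_j^{1/q}.$$
By \eqref{eq:L1} and \eqref{eq:levels}, $\|F_{j+1}-F_j\|_{L^1}\le C\Lambda_j^{d-p(d+1)}$, and the exponent is negative. Since $F_n\to F$ almost everywhere as $n\to\infty$, the convergence also holds in $L^1_\loc$. Moreover, $\dive F_{-n}\to0$ uniformly. Hence, in the sense of distributions,
\begin{equation}\label{eq:limit}
\dive(F_n-F_{-n})\to f.
\end{equation}

Fix $n$. For $-n\le j\le n$, we construct $\delta\Lambda_j$-Lipschitz maps $u^j,v^j$, open sets $\Omega_j$ of finite measure, and fields $G_j\in Y_{\Omega_j}$ such that
\begin{equation}\label{eq:invariant}
Ju^j-Jv^j+\dive G_j=\dive(F_j-F_{-n}).
\end{equation}
For $j=-n$ we take $u^j=v^j=G_j=0$ and $\Omega_j=\emptyset$. Given the objects with index $j$, put
$$N_j=\Lambda_j^{-d}\|G_j\|_{\Omega_j}+\delta|\Omega_j|^{1/q}.$$
Apply Lemma~\ref{lem:step} to $u^j/\Lambda_j$, $v^j/\Lambda_j$, and $G_j/\Lambda_j^d$, and scale back. This gives maps $u^{j+1},v^{j+1}$ with Lipschitz constant at most $C_0\Lambda_j=\delta\Lambda_{j+1}$, equal to $u^j,v^j$ outside $\Omega_j$. It also gives a set $\Omega'$ and a field $G'$ with
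$$\Lambda_j^{-d}\|G'\|_{\Omega'}+|\Omega'|^{1/q}\le C_0N_j.$$
We set $\Omega_{j+1}=\Omega'\cup U_j$ and $G_{j+1}=G'+F_{j+1}-F_j$. Then \eqref{eq:invariant} holds for $j+1$.

Since $\gamma^{-d}\le\delta$, we have that $N_{j+1}\le C_0\delta N_j+Cm_j^{1/q}$. By the choice of $\delta$,
$$\Lambda_{j+1}^\alpha N_{j+1}\le\tfrac12\Lambda_j^\alpha N_j+C\Lambda_j^\alpha m_j^{1/q}.$$
Taking $\ell^q$-norms and using \eqref{eq:levels}, we obtain, uniformly in $n$,
\begin{equation}\label{eq:sum}
\sum_{j=-n}^n\Lambda_j^{dp}N_j^q\le C.
\end{equation}
The sequence $(\Lambda_j)$ is geometric, so that almost everywhere
$$|Du^n|+|Dv^n|\le C\sum_{j=-n}^{n-1}\Lambda_j\chi_{\Omega_j}\le C\max_j\Lambda_j\chi_{\Omega_j}.$$
Since $|\Omega_j|\le CN_j^q$, it follows from \eqref{eq:sum} that $\|Du^n\|_{L^{dp}}+\|Dv^n\|_{L^{dp}}\le C$. Furthermore, by \eqref{eq:L1} and \eqref{eq:sum},
$$\|G_n\|_{L^1}\le C\Lambda_n^dN_n^{q(1+1/d)}\le C\Lambda_n^{d-p(d+1)}.$$

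Now let $n\to\infty$, keeping the final maps $u^n,v^n$ of each construction. By \eqref{eq:limit} and \eqref{eq:invariant}, $Ju^n-Jv^n\to f$ in the sense of distributions. After subtracting constants and passing to a subsequence, $u^n\rightharpoonup u$ and $v^n\rightharpoonup v$ in $W^{1,dp}_\loc$, where $Du$ and $Dv$ satisfy the same bound in $L^{dp}$. Since $dp>s_d$, (J1) gives $Ju-Jv=f$. It remains to change the sign of the first component of $v$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF84} E. Acerbi and N. Fusco, \emph{Semicontinuity problems in the calculus of variations}, Arch. Rational Mech. Anal. \textbf{86} (1984), 125--145.

\bibitem{Bal77} J. M. Ball, \emph{Convexity conditions and existence theorems in nonlinear elasticity}, Arch. Rational Mech. Anal. \textbf{63} (1977), 337--403.

\bibitem{Bog79} M. E. Bogovski\u\i, \emph{Solution of the first boundary value problem for an equation of continuity of an incompressible medium}, Dokl. Akad. Nauk SSSR \textbf{248} (1979), 1037--1040.

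\bibitem{BBM15} J. Bourgain, H. Brezis, and P. Mironescu, \emph{A new function space and applications}, J. Eur. Math. Soc. \textbf{17} (2015), 2083--2101.

\bibitem{BK98} D. Burago and B. Kleiner, \emph{Separated nets in Euclidean space and Jacobians of biLipschitz maps}, Geom. Funct. Anal. \textbf{8} (1998), 273--282.

\bibitem{CLMS93} R. Coifman, P.-L. Lions, Y. Meyer, and S. Semmes, \emph{Compensated compactness and Hardy spaces}, J. Math. Pures Appl. \textbf{72} (1993), 247--286.

\bibitem{DM90} B. Dacorogna and J. Moser, \emph{On a partial differential equation involving the Jacobian determinant}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{7} (1990), 1--26.

\bibitem{DGPSS20} L. D'Onofrio, L. Greco, K.-M. Perfekt, C. Sbordone, and R. Schiattarella, \emph{Atomic decompositions, two stars theorems, and distances for the Bourgain--Brezis--Mironescu space and other big spaces}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{37} (2020), 653--661.

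\bibitem{GKL21} A. Guerra, L. Koch, and S. Lindberg, \emph{The Dirichlet problem for the Jacobian equation in critical and supercritical Sobolev spaces}, Calc. Var. Partial Differential Equations \textbf{60} (2021), Paper No. 55.

\bibitem{GKL23} A. Guerra, L. Koch, and S. Lindberg, \emph{Nonlinear open mapping principles, with applications to the Jacobian equation and other scale-invariant PDEs}, Adv. Math. \textbf{415} (2023), Paper No. 108869.

\bibitem{Haj96} P. Haj\l asz, \emph{Sobolev spaces on an arbitrary metric space}, Potential Anal. \textbf{5} (1996), 403--415.

\bibitem{Hyt21} T. P. Hyt\"onen, \emph{The $L^p$-to-$L^q$ boundedness of commutators with applications to the Jacobian operator}, J. Math. Pures Appl. \textbf{156} (2021), 351--391.

\bibitem{Iwa97} T. Iwaniec, \emph{Nonlinear commutators and Jacobians}, J. Fourier Anal. Appl. \textbf{3} (1997), 775--796.

\bibitem{KS08} P. Koskela and E. Saksman, \emph{Pointwise characterizations of Hardy--Sobolev functions}, Math. Res. Lett. \textbf{15} (2008), 727--744.

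\bibitem{KRW15} K. Koumatos, F. Rindler, and E. Wiedemann, \emph{Differential inclusions and Young measures involving prescribed Jacobians}, SIAM J. Math. Anal. \textbf{47} (2015), 1169--1195.

\bibitem{Lin17} S. Lindberg, \emph{On the Hardy space theory of compensated compactness quantities}, Arch. Ration. Mech. Anal. \textbf{224} (2017), 709--742.

\bibitem{McM98} C. T. McMullen, \emph{Lipschitz maps and nets in Euclidean space}, Geom. Funct. Anal. \textbf{8} (1998), 304--314.

\bibitem{Mul90a} S. M\"uller, \emph{$\mathrm{Det}=\det$. A remark on the distributional determinant}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{311} (1990), 13--17.

\bibitem{Mul90b} S. M\"uller, \emph{Higher integrability of determinants and weak convergence in $L^1$}, J. Reine Angew. Math. \textbf{412} (1990), 20--34.

\bibitem{RY96} T. Rivi\`ere and D. Ye, \emph{Resolutions of the prescribed volume form equation}, NoDEA Nonlinear Differential Equations Appl. \textbf{3} (1996), 323--369.

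\bibitem{Ste70} E. M. Stein, \emph{Singular integrals and differentiability properties of functions}, Princeton University Press, 1970.

\bibitem{Ste93} E. M. Stein, \emph{Harmonic analysis: real-variable methods, orthogonality, and oscillatory integrals}, Princeton University Press, 1993.

\bibitem{Tak25} J. Tak\'a\v c, \emph{Failure of Lang's flat chain conjecture and non-regularity of the prescribed Jacobian equation}, preprint, 2025.

\end{thebibliography}

\end{document}
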